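# Irreducible $\ell$-modular representations of $p$-adic reductive groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected reductive group over a non-archimedean local field of residual characteristic $p$, and let $\ell\neq p$ be a prime. We show that the irreducible $\ell$-modular representations of $G$ with a given cuspidal support, up to unramified twist, are classified by the simple modules of a twisted extended affine Hecke algebra. There is no hypothesis on $G$, $p$ or $\ell$. For odd $\ell$ we also describe, by generators and relations, the layers of a finite filtration of the whole category of smooth representations, both modulo $\ell$ and over the Witt vectors.

## 1 Introduction

Let $G$ be a connected reductive group over a non-archimedean local field $F$ of residual characteristic $p$, and put $k=\overline{\mathbb F}_\ell$ with $\ell\ne p$. Smooth $k$-representations of $G$ carry the local information in congruences between automorphic forms, and one would like to classify the irreducible ones. Each has a cuspidal support, so the problem has two halves: to describe the cuspidal representations of Levi subgroups, and to describe the irreducible representations with a given cuspidal support.

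For classical groups and odd $p$, Kurinczuk and Stevens [KS] carried out the first half, and proved a quasi-projectivity theorem intended to open the second. In this article we treat the second half for every $G$, $p$ and $\ell$. Write $M^1$ for the subgroup of a Levi subgroup $M$ generated by its compact subgroups.

**Theorem A** (Theorems 6.2 and 7.1). Let $\sigma$ be an irreducible cuspidal $k$-representation of $M$, let $\sigma_0$ be an irreducible constituent of $\sigma|_{M^1}$, and put $\Pi=i_P(\operatorname{ind}_{M^1}^M\sigma_0)$.

1. The functor $\operatorname{Hom}_G(\Pi,-)$ gives a bijection from the irreducible $k$-representations of $G$ whose cuspidal support is an unramified twist of $(M,\sigma)$ to the simple right $\operatorname{End}_G(\Pi)$-modules.
2. The stabiliser of $\sigma_0$ in $N_G(M)/M^1$ is a semidirect product $W_a\rtimes\Omega$, with $W_a$ an affine Weyl group, and
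$$\operatorname{End}_G(\Pi)\simeq \mathcal H(W_a,(q_s))\rtimes k[\Omega,\mu]$$
for some parameters $q_s\in k\setminus\{0,1\}$ and a $2$-cocycle $\mu$.

This is the $p$-adic counterpart of the theorem of Geck, Hiss and Malle [GHM] for finite reductive groups. Classifications of this kind were known for general linear groups and their inner forms [Vig98, MS] and for unramified $\mathrm U(2,1)$ [Kur]. For tamely ramified groups, the Hecke algebras of Kim–Yu types are determined in [AFMO], with coefficients of characteristic $\ell$ allowed. If moreover $p$ does not divide the order of the Weyl group, the whole category is reduced to depth zero in [DF]. All these results use explicit types; we use none.

Over $\mathbb C$, the algebra $\operatorname{End}_G(\Pi)$ was studied by Heiermann [Hei] and Solleveld [Sol22], and Heiermann's description is used for banal $\ell$ in [Dro]. For general $\ell$ there is no unitarity, and $\sigma$ need be neither projective nor liftable to characteristic zero. Nor does the category split according to cuspidal support. Our second theorem provides a substitute for that splitting. Let $\mathfrak R^d$ be the category of smooth representations killed by every Jacquet functor to a Levi subgroup of semisimple rank less than $d$.

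**Theorem B** (Theorems 6.1 and 7.3). Let $\ell$ be odd, and take coefficients in $R=k$ or in the Witt ring $R=W(k)$. Each quotient $\mathfrak R^d/\mathfrak R^{d+1}$ is a product of module categories. Each algebra that occurs has an Iwahori–Matsumoto presentation over a finite $R$-algebra, which is Morita equivalent to a block of cuspidal representations of some $M^1$.

These presentations have the same shape as that of the pro-$p$ Iwahori Hecke algebra [Vig16]. The parameters in Theorem A can be obtained from characteristic zero, even when $\sigma$ does not lift.

**Theorem C** (Propositions 3.3 and 6.3). For each root, the Harish-Chandra $j$-function of $\sigma$ is either constant or a constant multiple of $c(x)c(x^{-1})$, where
$$c(x)=\frac{(1-t_0t_1x)(1+t_0t_1^{-1}x)}{1-x^2}.$$
The parameters attached to the root are those of $t_0^2,t_1^2$ which differ from $1$. This $j$-function is the reduction of that of any integral irreducible $\ell$-adic representation whose reduction contains $\sigma$, and such representations exist.

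**Theorem D** (Theorem 8.1). If $G$ is symplectic, unitary or odd special orthogonal, then $\operatorname{End}_G(\Pi)$ is a tensor product of affine Hecke algebras of types $A$ and $C$.

For odd $p$, the cuspidal representations of these groups are constructed in [KS] and classified in [KSS]. Their irreducible $\ell$-modular representations are therefore classified by cuspidal types and simple modules of these Hecke algebras.

We now outline the proof. As in [Hei, Sol22], we start from rational intertwining operators, which Dat [Dat05] defined in characteristic $\ell$. We prove that the $j$-function is finite and invertible at infinity, by combining Silberger's formula over $\mathbb C$ with the finiteness theorem of [DHKM]. This forces the polar part of a rank one operator to be a periodic sum over a family of parallel hyperplanes. Removing the part of the sum lying beyond a point $y$ leaves an isomorphism. An estimate at infinity shows that these isomorphisms are transitive, so each alcove has its own canonical model of $\Pi$. The Hecke relations come from comparing neighbouring alcoves. The passage between poles and Hecke relations goes back to [Lus, GKV], and the last step is modelled on alcove walks [Ram].

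Three things are not done here. We do not construct cuspidal representations. We do not list the simple modules of affine Hecke algebras at roots of unity, except in Corollary 8.2. And Theorem B does not say how the layers are glued.

## 2 Notation and background

Let $q$ be the cardinality of the residue field of $F$, and fix $\sqrt q$ compatibly in all coefficient rings. Representations are smooth. We write $i_P,r_P$ for the normalised parabolic functors, $N_P$ for the unipotent radical of $P$, and $\bar P$ for the opposite parabolic subgroup. The ring $R$ is $k$ or, if $\ell$ is odd, $W(k)$. General references are [Vig96, Wal].

**Theorem 2.1** ([DHKM, Theorem 1.2, Corollaries 1.3, 1.5, 1.6]). Take coefficients in a noetherian $\mathbb Z_\ell[\sqrt q]$-algebra.

1. A finitely generated representation is admissible over the image of the Bernstein centre, and this image is a finitely generated algebra.
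2. The functor $i_P$ is left adjoint to $r_{\bar P}$.
3. The functor $i_P$ preserves finite generation, and $r_P$ preserves admissibility.
4. An irreducible $\overline{\mathbb Q}_\ell$-representation is integral if and only if its cuspidal support is.

### 2.1 Cuspidal generators

Fix a Levi subgroup $M$. An $R[M^1]$-module is *cuspidal* if its coinvariants under the unipotent radicals of proper parabolic subgroups of $M$ vanish. A finitely generated cuspidal module $\sigma_0$ is admissible [Dat09, Lemme 4.2], so $D=\operatorname{End}_{M^1}(\sigma_0)$ is finite over $R$. We call a non-zero such $\sigma_0$ a *cuspidal generator* if:

- (a) each $N_G(M)$-conjugate of $\sigma_0$ is isomorphic to $\sigma_0$ or has no irreducible subquotient in common with it;
- (b) $\sigma_0$ is projective among the subquotients of direct sums of copies of $\sigma_0$;
- (c) either $D=k$, or $\ell$ is odd and the centre of $D$ is local.

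Let $\mathfrak C$ be the category of subquotients of direct sums of conjugates of $\sigma_0$. By (a) it is a product of categories indexed by the conjugates. By (b) each conjugate is projective in $\mathfrak C$.

If $\sigma$ is an irreducible cuspidal $k$-representation of $M$, then $\sigma|_{M^1}$ is semisimple of finite length, and its constituents are cuspidal generators. Here is a second source of examples.

**Lemma 2.2.** Let $\ell$ be odd. The category of cuspidal $R[M^1]$-modules is a product of blocks, each having a projective generator which is a cuspidal generator.

*Proof.* The depth decomposition [Dat09, Appendix A] is given by idempotents supported in $M^1$. It writes the category of $R[M^1]$-modules as a product of factors with finitely generated projective generators.

By Theorem 2.1(2), products of cuspidal $M$-modules are cuspidal. Using $\operatorname{ind}_{M^1}^M$, the same follows for $M^1$. So each of these generators has a largest cuspidal quotient, and this is a projective generator for the cuspidal modules of that depth. Its endomorphism ring is finite over the complete local ring $R$, and so has finitely many blocks, each with local centre.

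In each block take the sum of the indecomposable projectives, one from each isomorphism class. This satisfies (b) and (c). It satisfies (a) because conjugation permutes the blocks. ∎

From now on $\sigma_0$ is a cuspidal generator. Let $\mathcal P$ be the set of parabolic subgroups with Levi factor $M$, and put
$$\Sigma=\operatorname{ind}_{M^1}^M\sigma_0,\qquad \Pi_P=i_P\Sigma\quad(P\in\mathcal P).$$

### 2.2 The extended Weyl group

Let $K$ be the stabiliser of a special vertex in the apartment of a maximal split torus of $M$. Then $N_G(M)=M\,(N_G(M)\cap K)$.

Let $A_M$ be the split centre of $M$, and give $\mathfrak a=X_*(A_M)\otimes\mathbb R$ an $N_G(M)$-invariant inner product. The group $N_G(M)/M^1$ acts faithfully on $\mathfrak a$ by isometries: the lattice $M/M^1$ acts by translations, and $N_G(M)\cap K$ acts linearly.

The elements of $\mathcal P$ correspond to the chambers cut out by the roots of $A_M$. A reduced root $\alpha$ determines a unipotent group $N_\alpha$ and a Levi subgroup $M_\alpha$ in which $M$ is maximal. Put $d(P,Q)=\dim(N_Q\cap N_{\bar P})$. This is the sum of $\dim N_\alpha$ over the root hyperplanes separating $P$ and $Q$.

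Let $\widetilde W$ be the stabiliser of the class of $\sigma_0$ in $N_G(M)/M^1$. Let $\Lambda$ be its translation subgroup, and put $W=\widetilde W/\Lambda$.

For $w\in\widetilde W$, consider pairs $(n,\varphi)$, where $n$ lifts $w$ and $\varphi$ is a linear endomorphism of $\sigma_0$ with $\varphi\sigma_0(m)=\sigma_0(nmn^{-1})\varphi$ for $m\in M^1$. Let $D_w$ be the module of such pairs, taken modulo multiplication by the pairs $(m,\sigma_0(m))$. Then
$$\mathcal D=\bigoplus_{w\in\widetilde W}D_w$$
is a graded ring with $D_1=D$, and each $D_w$ contains a unit. Let $\widehat W$ be the group of homogeneous units. For $w\in W$, let $\mathcal D^w$ be the sum of the components lying over $w$. In particular $B=\mathcal D^1$ is $\operatorname{End}_M(\Sigma)$.

Write $n=m_nn_0$ with $m_n\in M$ and $n_0\in K$. The element $d=(n,\varphi)\in D_w$ defines a $G$-map $\Pi_P\to\Pi_{wP}$ by
$$(df)(g)(m)=\delta_{wP}^{1/2}(m_n)\,\varphi\big(f(n^{-1}g)(n^{-1}mn)\big).$$
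These maps compose according to the multiplication of $\mathcal D$. For $d\in B$, the map is induced by the corresponding endomorphism of $\Sigma$.

Let $A\subset A_M$ be the lattice obtained by evaluating cocharacters at a uniformiser. We embed $R[A]$ in the centre of $B$ by $a\mapsto(a,1)$; this element acts on $\Sigma$ as $a^{-1}$. Let $\mathcal S$ be the multiplicative set generated by the $1-a$ with $a\ne1$. Its elements are non-zero-divisors on $\mathcal D$, $\Sigma$ and $\Pi_P$.

## 3 Intertwining operators

### 3.1 Rational operators

Let $P,Q\in\mathcal P$. The geometric lemma [Vig96, II.2.19] filters $r_Q\Pi_P$ according to the $Q$-orbits on $P\backslash G$, with larger orbits giving submodules. By cuspidality, the non-zero graded pieces are the conjugates ${}^w\Sigma$ for $w\in N_G(M)/M$. The orbit of ${}^w\Sigma$ has dimension $d(wP,Q)$.

The group $A$ acts on $r_Q\Pi_P$ through $M$ and also through $B$. On ${}^w\Sigma$, the two actions differ by $w$ and by inversion. Choosing $a\in A$ with distinct conjugates, we see that $\mathcal S^{-1}r_Q\Pi_P$ is the direct sum of the localised pieces. Since $r_Q\Pi_P$ embeds in its localisation,
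$$r_Q\Pi_P\ \text{ lies in }\mathfrak C\text{ as an }M^1\text{-module.}\tag{3.a}$$

It also follows, by Frobenius reciprocity, that any $G$-map $\Pi_P\to\mathcal S^{-1}\Pi_Q$ commutes with the $N_G(M)$-invariants of $R[A]$. Such a map therefore extends to $\mathcal S^{-1}\Pi_P$. We call it a *rational operator*, and call it *regular* if it maps $\Pi_P$ into $\Pi_Q$.

The piece with $w=1$ is identified with $\Sigma$ by integration over $N_Q\cap N_{\bar P}$, the intersection with $K$ having volume one. Projection onto this piece defines a rational operator $J_{Q|P}$. These operators have the following standard properties ([Wal, IV.1], [Dat05, §7]).

- (J1) $J_{Q'|Q}J_{Q|P}=J_{Q'|P}$ if $d(P,Q')=d(P,Q)+d(Q,Q')$.
- (J2) If $P,Q$ are adjacent across $\alpha$, then $J_{Q|P}$ is induced from the corresponding operator for $M_\alpha$.
- (J3) $dJ_{Q|P}=J_{wQ|wP}\,d$ for $d\in D_w$.

The proofs apply to our coefficients. Indeed, the usual integrals converge in the completion of $\Sigma$ along a direction strictly dominant for $P$, and there they agree with the $J$'s.

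**Lemma 3.1.** Every rational operator from $\Pi_P$ to $\Pi_Q$ is uniquely of the form
$$\Phi=\sum_{w\in W}J_{Q|wP}\,b_w,\qquad b_w\in\mathcal S^{-1}\mathcal D^w.$$
If $\Phi$ is regular, and $d(wP,Q)$ is maximal among the $w$ with $b_w\neq0$, then $b_w\in\mathcal D^w$.

*Proof.* The module $\operatorname{Hom}_M({}^w\Sigma,\mathcal S^{-1}\Sigma)$ is $\mathcal S^{-1}\mathcal D^w$ if $w\in W$, and is zero otherwise. With Frobenius reciprocity this gives the first assertion.

In the second, the map $r_Q\Pi_P\to\Sigma$ adjoint to $\Phi$ vanishes on the submodule given by the larger orbits. It therefore induces a map ${}^w\Sigma\to\Sigma$, which is $b_w$ up to a unit. ∎

We call such a $b_w$ a *leading coefficient* of $\Phi$.

For $P,Q$ adjacent across $\alpha$, the operator $J_{P|Q}J_{Q|P}$ commutes with $B$. By Lemma 3.1 it is a central element $j_\alpha$ of $\mathcal S^{-1}B$, and it is unchanged when $P$ and $Q$ are exchanged. By (J1), in general,
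$$J_{Q'|Q}J_{Q|P}=\Big(\prod j_\alpha\Big)J_{Q'|P},\tag{3.b}$$
where the product is over the root hyperplanes separating $Q$ from both $P$ and $Q'$.

### 3.2 The $j$-function at infinity

In this subsection $M$ is maximal in $G$. The valuation argument in the next lemma follows the ideas of [Dat05].

**Lemma 3.2.** Let $(L,\nu)$ be either $\overline{\mathbb Q}_\ell$, or an algebraic closure of $k(X)$ with a real valuation trivial on $k$. Let $\rho$ be an irreducible cuspidal representation of $M$, integral in the first case and defined over $k$ in the second. Let $\chi:M\to L^\times$ be unramified, with $\nu\circ\chi$ non-zero on $M\cap G^1$. Then $i_P(\rho\chi)$ is irreducible.

*Proof.* After twisting, we may assume that $\nu\circ\chi$ vanishes on the split centre of $G$. Let $R'$ be a finite extension of $\mathbb Z_\ell[\sqrt q]$, respectively $k$, over which $\rho$ has a model $\rho'$. Let $U$ be a small open pro-$p$ subgroup, normal in $K$ and with an Iwahori decomposition. We take $U$ small enough that every constituent $V$ of $i_P(\rho\chi)$ has $V^U\ne0$.

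By Theorem 2.1, $i_P(\rho'\otimes R'[M/M^1])^U$ is finite over the Bernstein centre. So every element of $M/M^1$ acts on it by an operator integral over the centre. If some $V^U$ contained a lattice stable under the Hecke algebra, the centre would act on $V$ by integral scalars. All values of $\chi$ would then be integral, which is false. So no $V^U$ contains a stable lattice.

On the other hand, by the Cartan decomposition the Hecke algebra is a finite sum $\sum h_iCh_i'$. Here $C$ is the finitely generated commutative algebra spanned by the double cosets $UaU$, with $a$ dominant in a maximal split torus. By Jacquet's lemma, the non-zero eigenvalues of $UaU$ on $V^U$ are, up to powers of $\sqrt q$, eigenvalues of $a$ on the Jacquet module it defines. Hence $V^U$ does contain a stable lattice if dominant central elements have integral eigenvalues on all standard Jacquet modules of $V$.

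Now the proper standard Jacquet modules of $i_P(\rho\chi)$ have just two irreducible constituents in total. They are $\rho\chi$ at $P$, and a conjugate of $\rho\chi$ at the standard conjugate of $\bar P$. Exactly one of the two violates the integrality condition. Every $V$ must account for that one, so there is only one $V$. ∎

Write $\delta_P=q^{-v}$ with $v:M\to\mathbb Z$, and let $\chi=X^v$. We need the $j$-function of an arbitrary finitely generated representation $V$ of $M$, over a ring as in Theorem 2.1.

Let $Z$ be the image of the Bernstein centre in $\operatorname{End}(V)$. Let $Z(X)$ be the localisation of $Z[X]$ at the polynomials whose highest and lowest non-zero coefficients are units. Put $V_X=V\otimes_ZZ(X)$, twisted by $\chi$. Choose $a\in A\cap G^1$ with $v(a)>0$.

Apply the geometric lemma to $r_Qi_{Q'}V_X$, for $Q,Q'\in\{P,\bar P\}$. On the piece $V_X$, the element $a$ acts by $X^{v(a)}$ times a unit of $Z$. On each other piece, it acts by $X^e$, for some $e\ne v(a)$, times an automorphism of a Jacquet module of $V$. By Theorem 2.1, this automorphism satisfies a monic polynomial over $Z$ with unit constant term. The resulting resultants are units of $Z(X)$, so $V_X$ splits off canonically.

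Thus $J_{\bar P|P}$ and $J_{P|\bar P}$ are defined for $V_X$, and their composite is induced by an element
$$j_V(X)\in\operatorname{End}(V)\otimes_ZZ(X).$$
It is natural in $V$ and compatible with change of coefficients. It has Laurent expansions at $X=0$ and $X=\infty$.

**Proposition 3.3.**

1. For every $V$, the function $j_V$ has no pole at $0$ or $\infty$.
2. Let $\sigma$ be an irreducible cuspidal $k$-representation of $M$. There is an integral irreducible $\overline{\mathbb Q}_\ell$-representation $\tilde\sigma$ whose reduction contains $\sigma$. For any such $\tilde\sigma$, the function $j_\sigma$ is the reduction of $j_{\tilde\sigma}$. Moreover $j_\sigma(0)$ and $j_\sigma(\infty)$ are non-zero.

*Proof.* Identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$. Let $\tilde\sigma$ be irreducible, with cuspidal support $(M',\rho)$. Up to a non-zero constant, $j_{\tilde\sigma}$ is the product of the rank one functions $j_\beta(\rho\chi)$, over the reduced roots $\beta$ of $A_{M'}$ in $N_P$ [Wal, IV.3]. By the theorem of Harish-Chandra and Silberger ([Sil, Theorem 1.6], see also [Hei, §1]), each factor is a non-zero constant or a non-zero multiple of
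$$\frac{(1-a_\beta Y)(1-a_\beta Y^{-1})(1+b_\beta Y)(1+b_\beta Y^{-1})}{(1-Y^2)(1-Y^{-2})}.\tag{3.c}$$
Here $a_\beta,b_\beta>0$, and $Y$ is a non-zero constant times a non-zero power of $X$. So $j_{\tilde\sigma}$ is finite and non-zero at $0$ and $\infty$.

(1) By naturality it is enough to treat $V=\mathbb Z_\ell[\sqrt q][M/U]$. A polar coefficient of $j_V$ is then an element of a Hecke algebra which kills every irreducible complex representation. Such an element is zero.

(2) Choose an open pro-$p$ subgroup $U$ with $\sigma^U\ne0$, and a finite extension $\mathcal O$ of $\mathbb Z_\ell[\sqrt q]$ over whose residue field $\sigma^U$ is defined. Complete the Hecke algebra of $(M,U)$ over $\mathcal O$ at the maximal ideal of its centre which kills $\sigma^U$. The completion is $\mathcal O$-flat and finite over a complete local ring. It therefore has an idempotent $e$ which is non-zero on $\sigma^U$ and kills the other simple modules.

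By flatness, $e$ survives inverting $\ell$, so it acts non-trivially on some simple module over $\overline{\mathbb Q}_\ell$. This module is integral, and its reduction contains $\sigma^U$. This gives $\tilde\sigma$. Naturality, applied to a lattice in $\tilde\sigma$, shows that $j_{\tilde\sigma}$ reduces to $j_\sigma$.

The cuspidal support $\rho$ is integral by Theorem 2.1(4). Suppose that $X\in\overline{\mathbb Q}_\ell^\times$ is not a unit. Then the rank one operators for $\rho\chi$ are defined and non-zero, and by Lemma 3.2 they are isomorphisms. So the zeros and poles of $j_{\tilde\sigma}$ are units, and
$$j_{\tilde\sigma}=c\prod_{i=1}^r\frac{1-y_iX}{1-z_iX}$$
with all $y_i,z_i$ units. Lemma 3.2 over $\overline{k(X)}$ shows that $j_\sigma\neq0$. Hence $c$ is also a unit, and the last assertion follows. ∎

## 4 Rank one

Fix a reduced root $\alpha$, and let $P,Q\in\mathcal P$ be adjacent across $\alpha$, with $N_\alpha\subset P$. The subgroup of $\Lambda$ represented in $M_\alpha^1$ is infinite cyclic. Let $h$ be its generator with $\alpha(h)>0$, and choose $z=h^N\in A$ with $N>0$.

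Consider the elements of $\widetilde W$ represented in $M_\alpha^1\setminus M$. If there are any, they are the reflections $s_m=h^ms_0$, for $m\in\mathbb Z$, in hyperplanes $H_m=H_0+\frac m2h$. Let $\mathfrak H_\alpha$ be this set of hyperplanes, which may be empty. For a point $y$ on none of them, write $H>y$ if $\alpha$ is larger on $H$ than at $y$.

Call a family $\gamma_{H_m}=\gamma_m\in D_{s_m}$ *periodic* if each $\gamma_m$ commutes with $D$, and $x\gamma_mx^{-1}=\gamma_{m+2}$ for the units $x\in D_h$. In that case $\gamma_{m+2N}=z^2\gamma_m$, and we sum the geometric series by setting
$$\sum_{m\ge m_0}\gamma_m=(1-z^2)^{-1}\sum_{m_0\le m<m_0+2N}\gamma_m=-\sum_{m<m_0}\gamma_m.\tag{4.a}$$

**Proposition 4.1.** There is a unique periodic family $(\gamma_H)_{H\in\mathfrak H_\alpha}$ such that, for all $y$, the operators
$$\tau^y_{Q|P}=J_{Q|P}-\sum_{H>y}\gamma_H,\qquad \tau^y_{P|Q}=J_{P|Q}-\sum_{H<y}\gamma_H$$
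are regular. Their composite, in either order, is a unit $v_\alpha$ of the centre of $D$, independent of $y$, and
$$j_\alpha=v_\alpha+\Big(\sum_{H>y}\gamma_H\Big)^2.$$
For $\hat w\in\widehat W$ lying over $w$, we have $\hat w\gamma_H\hat w^{-1}=\gamma_{wH}$ and $\hat wv_\alpha\hat w^{-1}=v_{w\alpha}$.

*Proof.* If two periodic families both work, then by Lemma 3.1 the series for their difference is a finite sum. By periodicity the difference is zero. This proves uniqueness, and the equivariance will then follow from (J3). For the rest we may assume, by (J2), that $G=M_\alpha$. Then $W$ has order at most two. We write $s$ for its non-trivial element, and put $\mathcal D^s=0$ if there is none.

*Step 1: a regular operator.* The module $r_Q\Pi_P$ contains $\Sigma$ as the piece of the open orbit. The quotient is zero or a conjugate of $\Sigma$. By (3.a) and the projectivity of the conjugates of $\sigma_0$ in $\mathfrak C$, this extension of $M$-modules splits. A retraction onto $\Sigma$ gives a regular operator $J_{Q|P}-\Gamma$, with $\Gamma\in\mathcal S^{-1}\mathcal D^s$.

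By Lemma 3.1, $\Gamma$ is unique modulo $\mathcal D^s$. Since $J_{Q|P}$ commutes with $B$, so does the class of $\Gamma$ modulo $\mathcal D^s$. Commuting with $z$ gives $(1-z^2)\Gamma\in\mathcal D^s$.

*Step 2: its support.* For an unramified character $\psi:G\to R^\times$, define a linear automorphism of $\Pi_P$ and of $\Pi_Q$ by
$$(U_\psi f)(g)(m)=\psi(mg)f(g)(m).$$
Conjugation by $U_\psi$ preserves regularity, fixes the $J$'s, and multiplies $D_w$ by $\psi(w)$. It therefore fixes the class of $(1-z^2)\Gamma$ in $\mathcal D^s/(1-z^2)\mathcal D^s$.

This quotient is graded by $G/G^1$. For each non-zero degree there is a $\psi$ whose value there, minus $1$, is a unit. So the class has degree zero, and we may choose $\Gamma$ with $(1-z^2)\Gamma\in\bigoplus_mD_{s_m}$. If $\mathfrak H_\alpha$ is empty, this says that $\Gamma=0$.

*Step 3: periodicity.* Expand $\Gamma$ in positive powers of $z$, as $\sum\gamma_m$ with $\gamma_m\in D_{s_m}$. This series commutes with $B$ up to finite sums. Hence, for large $m$, the term $\gamma_m$ commutes with $D$ and satisfies $x\gamma_mx^{-1}=\gamma_{m+2}$. Redefine the other $\gamma_m$ by this rule. The new family is periodic, and all the $\tau^y_{Q|P}$ are regular.

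*Step 4: the opposite operator.* In the same way we obtain a periodic family $\gamma'$ for $J_{P|Q}$. Put $\Gamma=\sum_{H>y}\gamma_H$ and $\Gamma'=\sum_{H<y}\gamma'_H$. The operator
$$(J_{P|Q}-\Gamma')(J_{Q|P}-\Gamma)=j_\alpha+\Gamma'\Gamma-J_{P|Q}(\Gamma+\Gamma')$$
is regular, so $\Gamma+\Gamma'\in\mathcal D^s$ by Lemma 3.1. By (4.a), the series $\sum_{H>y}(\gamma_H-\gamma'_H)$ is then a finite sum, so $\gamma'=\gamma$ and $\Gamma'=-\Gamma$.

The composite is therefore $b=j_\alpha-\Gamma^2$, and the same holds in the other order. By Lemma 3.1, $b\in B$. It is fixed by all the $U_\psi$, so $b\in\bigoplus_mD_{h^m}$.

*Step 5: the composite is constant.* Number the hyperplanes so that $H_{-1}<y<H_0$. By (4.a),
$$\Gamma^2=-\sum_{m\ge0>m'}\gamma_m\gamma_{m'}=-\sum_{m\ge0>m'}\gamma_{m'}\gamma_m.$$
These are the expansions of $\Gamma^2$ in the directions $h$ and $-h$. They involve only strictly positive, respectively strictly negative, powers of $h$.

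Multiplication of functions by $X^{v(m)}$ untwists $\Sigma_X$. It identifies $j_\Sigma(X)$ with the result of multiplying each component $D_\lambda$ of $j_\alpha$ by $X^{\pm v(\lambda)}$. So Proposition 3.3(1) shows that $b$ has no component in $D_{h^m}$ for $m\neq0$.

Thus $b=v_\alpha$ is the constant term of $j_\Sigma$. It is independent of $y$ and central in $D$. On an irreducible quotient $\sigma$ of $\Sigma/\ell\Sigma$ it acts by $j_\sigma(0)$, which is non-zero by Proposition 3.3(2). Since the centre of $D$ is local, $v_\alpha$ is a unit. ∎

We now normalise. Choose square roots $v_\alpha^{1/2}=v_{-\alpha}^{1/2}$ in the centre of $D$, equivariantly under $\widehat W$. To do so, choose roots in the residue field $k$ that are constant on orbits. If $D\neq k$, lift them by Hensel's lemma, which applies by (c).

Divide $J_{Q|P}$ by the product of the $v_\alpha^{1/2}$ over the hyperplanes separating $P$ and $Q$, and rescale the $\gamma_H$ accordingly. Properties (J1)–(J3) still hold, and **from now on $v_\alpha=1$**.

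## 5 Canonical isomorphisms

Fix $y\in\mathfrak a$ lying on no hyperplane of any $\mathfrak H_\alpha$. Call a linear form $\xi$ on $\mathfrak a$ *generic* if it is non-zero on the element $h$ attached to each root. The set of generic forms is stable under $W$ and under negation.

For $b=\sum b_w\in\mathcal D$, put
$$|b|_\xi=\max\{\xi(wy-y):b_w\ne0\}.$$
We have $|cb|_\xi=|c|_\xi+|b|_\xi$ for $c\in\mathcal S$, so this function extends to $\mathcal S^{-1}\mathcal D$. The identity $ww'y-y=(wy-y)+w(w'y-y)$, where the last $w$ acts through its linear part, gives
$$|bb'|_\xi\le|b|_\xi+|b'|_{\xi\circ w}\qquad(b\in\mathcal S^{-1}\mathcal D^w).\tag{5.a}$$
Call a rational operator *negligible* if all its coefficients in Lemma 3.1 satisfy $|b_w|_\xi<0$ for every generic $\xi$.

**Lemma 5.1.**

1. For adjacent $P,Q$, the operator $\tau^y_{Q|P}-J_{Q|P}$ is negligible.
2. The operator $J_{Q'|Q}J_{Q|P}-J_{Q'|P}$ is negligible. The composite of a negligible operator with a $J$, or with another negligible operator, is negligible.
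3. A regular negligible operator is zero.

*Proof.* (1) If $H>y$, the reflection in $H$ moves $y$ by a positive multiple of $h$. If $\xi(h)<0$, then $|1-z^2|_\xi=0$, and (4.a) gives $|\sum_{H>y}\gamma_H|_\xi<0$. If $\xi(h)>0$, write the same element as $-\sum_{H<y}\gamma_H$ and argue symmetrically.

(2) By Proposition 4.1, part (1) and (5.a), we have $|j_\alpha-1|_\xi<0$ for generic $\xi$. Now use (3.b), (J3) and (5.a).

(3) A leading coefficient of a non-zero regular operator is a non-zero element $b$ of $\mathcal D$. Such an element satisfies $|b|_\xi+|b|_{-\xi}\ge0$. ∎

**Proposition 5.2.** For all $P,Q\in\mathcal P$ there is a unique regular operator $\tau^y_{Q|P}$ whose difference with $J_{Q|P}$ is negligible. These operators are isomorphisms. They commute with $D$ and satisfy
$$\tau^y_{Q'|Q}\tau^y_{Q|P}=\tau^y_{Q'|P},\qquad d\,\tau^y_{Q|P}=\tau^{wy}_{wQ|wP}\,d\quad(d\in D_w).$$
All the terms of $\tau^y_{Q|P}-J_{Q|P}$ are of the form $J_{Q|wP}b_w$ with $d(wP,Q)<d(P,Q)$.

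*Proof.* Multiply the operators of Proposition 4.1 along any gallery from $P$ to $Q$. By Lemma 5.1(1) and (2), the product differs from $J_{Q|P}$ by a negligible operator. By Lemma 5.1(3), it does not depend on the gallery. This gives existence, uniqueness and transitivity, and hence invertibility. The equivariance follows from that in Proposition 4.1.

For the last assertion, expand the product along a minimal gallery, and use (J3) to move the coefficients to the right. A term involving some $\gamma_H$ becomes a product of $J$'s along a gallery from some $wP$ to $Q$. The total length of this gallery, measured by $d$, is less than $d(P,Q)$. Now apply (3.b). ∎

In particular, the isomorphism class of $\Pi_P$ does not depend on $P$.

## 6 Hecke algebras

Let $\mathfrak H$ be any $\widetilde W$-stable subset of $\bigcup_\alpha\mathfrak H_\alpha$ which contains every $H$ with $\gamma_H\neq0$. We call its elements *walls*, and the connected components of its complement *alcoves*.

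By [Bou, V.3], the reflections in the walls generate an affine Weyl group $W_a$, which acts simply transitively on the alcoves. Fix an alcove $\mathbf c$, with stabiliser $\Omega$ in $\widetilde W$. Then $\widetilde W=W_a\rtimes\Omega$. Let $l(w)$ be the number of walls separating $\mathbf c$ from $w\mathbf c$. For a simple reflection $s$, in a wall $H$ of $\mathbf c$, write $\gamma_s=\gamma_H$.

**Theorem 6.1.** There is an $R$-linear bijection $d\mapsto T_d$ from $\mathcal D$ to $\operatorname{End}_G(\Pi_P)$, with $T_1=1$, such that:

1. $T_dT_{d'}=T_{dd'}$ whenever $d\in D_w$, $d'\in D_{w'}$ and $l(ww')=l(w)+l(w')$;
2. $T_{\hat s}T_{\hat s^{-1}}=1+T_{\gamma_s}$ for every simple reflection $s$ and every unit $\hat s\in D_s$.

*Proof.* The operators $\tau^y$ depend only on the alcove $\mathbf a$ containing $y$, and we write them as $\tau^{\mathbf a}$. Let $\Pi^{\mathbf a}$ be the representation obtained by identifying all the $\Pi_Q$ by means of the $\tau^{\mathbf a}$. An element $d\in D_w$ maps $\Pi^{\mathbf a}$ to $\Pi^{w\mathbf a}$.

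The identity map of $\Pi_Q$ defines an isomorphism $\Theta^Q_{\mathbf a,\mathbf b}:\Pi^{\mathbf b}\to\Pi^{\mathbf a}$. Suppose that no wall of $\mathfrak H_\alpha$ separates $\mathbf a$ from $\mathbf b$. Then $\tau^{\mathbf a}=\tau^{\mathbf b}$ for parabolic subgroups adjacent across $\alpha$. By using minimal galleries, we see that $\Theta^Q_{\mathbf a,\mathbf b}$ depends only on the position of $Q$ relative to those $\alpha$ which do have a separating wall.

Define $\Theta_{\mathbf a,\mathbf b}=\Theta^Q_{\mathbf a,\mathbf b}$, where $Q$ is chosen so that each such root, taken with $N_\alpha\subset Q$, is larger on the side of $\mathbf a$. The chamber containing a generic vector from $\mathbf b$ to $\mathbf a$ is such a $Q$. The maps $\Theta_{\mathbf a,\mathbf b}$ are equivariant under $\mathcal D$.

If $\mathbf b$ lies on a minimal gallery of alcoves from $\mathbf a$ to $\mathbf a'$, then a choice of $Q$ for $(\mathbf a,\mathbf a')$ serves for both halves. So $\Theta_{\mathbf a,\mathbf b}\Theta_{\mathbf b,\mathbf a'}=\Theta_{\mathbf a,\mathbf a'}$ in that case. Put
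$$T_d=\Theta_{\mathbf c,w\mathbf c}\circ d\in\operatorname{End}_G(\Pi^{\mathbf c})\qquad(d\in D_w).$$
Relation (1) follows at once.

For (2), let $H\in\mathfrak H_\alpha$ be the wall of $s$, with $\alpha$ larger on the side of $\mathbf c$, and put $\mathbf c'=s\mathbf c$. Choose $Q^+,Q^-$ adjacent across $\alpha$, with $N_\alpha\subset Q^+$. Then $sQ^-=Q^+$. The map $\Theta_{\mathbf c,\mathbf c'}$ is the identity of $\Pi_{Q^+}$, and $\Theta_{\mathbf c',\mathbf c}$ is the identity of $\Pi_{Q^-}$. By Proposition 4.1,
$$\tau^{\mathbf c'}_{Q^+|Q^-}=\tau^{\mathbf c}_{Q^+|Q^-}+\gamma_H.$$
Realising $\Pi^{\mathbf c}$ on $\Pi_{Q^-}$, we obtain
$$T_{\hat s}T_{\hat s^{-1}}=\Theta_{\mathbf c,\mathbf c'}\Theta_{\mathbf c',\mathbf c}=\tau^{\mathbf c}_{Q^-|Q^+}\tau^{\mathbf c'}_{Q^+|Q^-}=1+\tau^{\mathbf c}_{Q^-|Q^+}\gamma_H=1+T_{\gamma_s}.$$

It remains to prove bijectivity. Realise $\Pi^{\mathbf c}$ on $\Pi_P$, and put
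$$Y_d=\tau^{\mathbf c}_{P|wP}\,d=\Theta^{wP}_{\mathbf c,w\mathbf c}\circ d\qquad(d\in D_w).$$
By Proposition 5.2, $Y_d$ is $J_{P|wP}\,d$ plus terms with a smaller value of $d(\,\cdot\,,P)$. Removing leading coefficients one at a time, as Lemma 3.1 allows, shows that $Y:\mathcal D\to\operatorname{End}_G(\Pi_P)$ is bijective.

Write a unit of $D_w$ as $\hat w=\hat s_1\cdots\hat s_r\hat\omega$, with $r=l(w)$ and $\hat\omega$ lying over $\Omega$. Factor $\Theta^{wP}_{\mathbf c,w\mathbf c}$ along the corresponding gallery of alcoves. For adjacent alcoves, $\Theta^Q_{\mathbf a,\mathbf b}$ is either $\Theta_{\mathbf a,\mathbf b}$ or $\Theta_{\mathbf b,\mathbf a}^{-1}$. Hence
$$Y_{\hat w}=X_1\cdots X_rT_{\hat\omega},\qquad X_i\in\{T_{\hat s_i},\ (T_{\hat s_i^{-1}})^{-1}\}.$$
By (2), the two possibilities for $X_i$ differ by an element of $D$. So $Y_{\hat w}-T_{\hat w}$ is a sum of elements $T_{d'}$ with $d'\in D_{w'}$ and $l(w')<l(w)$. Thus $Y$ is the composite of $T$ with a unitriangular automorphism of $\mathcal D$, and $T$ is bijective. ∎

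Relations (1) and (2) determine all products, so they give a presentation of the algebra.

**For the rest of this section $\sigma_0$ is irreducible over $k$.** Then $D=k$, and $\widehat W$ is a central extension of $\widetilde W$ by $k^\times$.

**Theorem 6.2.** Take $\mathfrak H=\{H:\gamma_H\ne0\}$. There are parameters $q_s\in k\setminus\{0,1\}$, constant on $\widetilde W$-conjugacy classes, and a $2$-cocycle $\mu$ on $\Omega$, such that
$$\operatorname{End}_G(\Pi_P)\simeq\mathcal H(W_a,(q_s))\rtimes k[\Omega,\mu].$$

*Proof.* For each wall $H$, the element $\gamma_H^2$ is a non-zero scalar, and it is constant on orbits of walls. Choose square roots $u_H$, also constant on orbits, and put $\hat s_H=\gamma_H/u_H$. Then $\hat s_H^2=1$ and $\hat w\hat s_H\hat w^{-1}=\hat s_{wH}$.

The second identity implies the braid relations among the simple $\hat s$. Indeed, if $st$ has order $m$, the alternating product $sts\cdots$ with $m-1$ factors conjugates the next letter to $t$. So $W_a$ lifts to a normal subgroup of $\widehat W$, and $\widehat W=W_a\rtimes\widehat\Omega$, where $\widehat\Omega$ is a central extension of $\Omega$. This extension defines $\mu$.

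Relation (2) of Theorem 6.1 becomes $T_{\hat s}^2=u_sT_{\hat s}+1$. Write $u_s=t_s-t_s^{-1}$ and $q_s=t_s^2$, so that $q_s\ne1$. Then $(t_sT_{\hat s}-q_s)(t_sT_{\hat s}+1)=0$, and Theorem 6.1 gives the isomorphism. ∎

**Proposition 6.3.** If $\mathfrak H_\alpha$ is empty, then $j_\alpha=1$. Otherwise there are $x\in D_h$ and $t_0,t_1\in k^\times$ such that
$$j_\alpha=c(x)c(x^{-1}),\qquad c(x)=\frac{(1-t_0t_1x)(1+t_0t_1^{-1}x)}{t_0(1-x^2)}.$$
The hyperplane $H_m$ has parameter $t_0^2$ or $t_1^2$, according to the parity of $m$, and $\gamma_m=0$ exactly when this parameter is $1$. The function $j_\alpha$ determines the unordered pair of parameters, each up to inversion. It is constant only if all the $\gamma_m$ vanish.

*Proof.* Choose units $\hat s\in D_{s_0}$ and $x\in D_h$ with $\hat s^2=1$ and $\hat sx\hat s=x^{-1}$. Each $x^m\hat s$ has square $1$. By periodicity, $\gamma_m=u_mx^m\hat s$ with $u_{m+2}=u_m$. So
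$$\sum_{m\ge0}\gamma_m=g(x)\hat s,\qquad g(x)=\frac{u_0+u_1x}{1-x^2},$$
and $j_\alpha=1+g(x)g(x^{-1})$ by Proposition 4.1.

Write $u_i=t_i-t_i^{-1}$. Then $c(x)=t_0-g(x)$ and $g(x)+g(x^{-1})=u_0$, which gives the formula.

The numerator of $j_\alpha-1$ is $u_0^2+u_1^2+u_0u_1(x+x^{-1})$. It determines the pair $\{u_0^2,u_1^2\}$, and $u_i^2=t_i^2+t_i^{-2}-2$. Finally, $g(x)g(x^{-1})$ vanishes at $x=0$, so it is constant only if $g=0$. ∎

Together with Proposition 3.3, applied to $M\subset M_\alpha$, this proves Theorem C.

## 7 Classification

Let $\sigma$ be an irreducible cuspidal $k$-representation of $M$, with constituent $\sigma_0$, and write $\Pi=\Pi_P$. The irreducible subquotients of $\Sigma$ are the unramified twists of $\sigma$, and each of them is a quotient of $\Sigma$.

The *series* of $\sigma$ is the set of irreducible representations of $G$ which embed in $i_Q\sigma'$, for some $Q\in\mathcal P$ and some unramified twist $\sigma'$ of $\sigma$. By the uniqueness of cuspidal support [Vig96, II.2.20], the series partition the irreducible representations.

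**Theorem 7.1.** The functor $\operatorname{Hom}_G(\Pi,-)$ induces a bijection from the series of $\sigma$ to the simple right $\operatorname{End}_G(\Pi)$-modules.

*Proof.* We first show that the series consists of the irreducible quotients of $\Pi$.

Suppose that $V\subset i_Q\sigma'$ is irreducible. Then $r_QV\ne0$, and its constituents are conjugates of $\sigma'$. By second adjointness, $V$ is a quotient of $i_{\bar Q}\sigma''$ for one such conjugate $\sigma''$. Hence $V$ is a quotient of some $\Pi_{Q'}$, and $\Pi_{Q'}\simeq\Pi$ by Proposition 5.2.

Conversely, if $V$ is a quotient of $\Pi$, then $r_{\bar P}V$ is a non-zero quotient of $r_{\bar P}\Pi$. It has an irreducible quotient conjugate to a twist of $\sigma$, and Frobenius reciprocity puts $V$ in the series.

Next, second adjointness gives
$$\operatorname{Hom}_G(\Pi,V)=\operatorname{Hom}_{M^1}(\sigma_0,r_{\bar P}V).\tag{7.a}$$
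If $V$ is a subquotient of a direct sum of copies of $\Pi$, then $r_{\bar P}V$ is a semisimple $M^1$-module, by (3.a). So $\operatorname{Hom}_G(\Pi,-)$ is exact on such representations. In particular $\Pi$ is quasi-projective, and it is finitely generated by Theorem 2.1.

By Arabia's theorem [Vig98, Appendix, Théorème 10], for a finitely generated quasi-projective $\Pi$, this functor matches the irreducible quotients of $\Pi$ with the simple right $\operatorname{End}_G(\Pi)$-modules. ∎

**Corollary 7.2.** Put $E=\operatorname{End}_G(\Pi)$ and $\mathcal N=\operatorname{Hom}_M(\Sigma,\sigma)\otimes_BE$. A member $V$ of the series has the same multiplicity in $i_P\sigma$ as $\operatorname{Hom}_G(\Pi,V)$ has in $\mathcal N$. The representation $i_P\sigma$ is irreducible if and only if $\mathcal N$ is simple. In particular, it is irreducible if no non-trivial element of $N_G(M)/M$ carries $\sigma$ to an unramified twist of itself.

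*Proof.* Present $\sigma$ by copies of $\Sigma$ and apply the exact functor (7.a). This gives $\operatorname{Hom}_G(\Pi,i_P\sigma)=\mathcal N$. The functor kills exactly the constituents outside the series, which proves the first claim.

Every irreducible subrepresentation or quotient of $i_P\sigma$ lies in the series. So if $\mathcal N$ is simple, the one constituent in the series is both a subrepresentation and a quotient. It is then a direct summand, and its complement is zero. The converse is clear. In the last case $W=1$, so $E=B$ and $\mathcal N$ is simple. ∎

**Theorem 7.3.** Let $\ell$ be odd and let $R$ be $k$ or $W(k)$. Let $(M,\sigma_0)$ run over the $G$-conjugacy classes of pairs in which $M$ has semisimple rank $d$ and $\sigma_0$ is one of the generators of Lemma 2.2. Then the functors $\operatorname{Hom}_G(\Pi_P,-)$ give an equivalence
$$\mathfrak R^d/\mathfrak R^{d+1}\simeq\prod_{(M,\sigma_0)}\operatorname{Mod}\text{-}\operatorname{End}_G(\Pi_P).$$
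Each algebra on the right is described by Theorem 6.1.

*Proof.* Each $\Pi_P$ is finitely generated, and lies in $\mathfrak R^d$ by the geometric lemma. If $V\in\mathfrak R^d$, then $r_{\bar P}V$ is cuspidal. Since $\sigma_0$ is projective among cuspidal modules, (7.a) shows that $\Pi_P$ is projective in $\mathfrak R^d$.

The $\sigma_0$ generate the cuspidal modules, and $\Pi_P$ is independent of $P$. So an object $V$ of $\mathfrak R^d$ is killed by all our functors exactly when all its Jacquet modules in semisimple rank $d$ vanish, that is, when $V\in\mathfrak R^{d+1}$. By the geometric lemma again, there are no non-zero maps between the $\Pi_P$ of non-conjugate pairs.

The theorem now follows from Gabriel's description of the quotient of a Grothendieck category by the joint kernel of a set of finitely generated projectives. ∎

## 8 Classical groups

Let $G$ be symplectic, unitary or odd special orthogonal, with $\operatorname{char}F\ne2$; we allow $p=2$. Let $F'$ be the quadratic extension of $F$ in the unitary case, and $F'=F$ otherwise. Write $\rho^\theta$ for the conjugate dual of a representation $\rho$ of $\mathrm{GL}_n(F')$. After conjugating and twisting, any cuspidal pair has the form
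$$M=\prod_i\mathrm{GL}_{n_i}(F')^{m_i}\times G_0,\qquad\sigma=\bigotimes_i\rho_i^{\otimes m_i}\otimes\pi_0.$$
Here, for $i\ne j$, the representation $\rho_i$ is not an unramified twist of $\rho_j$ or of $\rho_j^\theta$.

**Theorem 8.1.** We have $\operatorname{End}_G(\Pi)\simeq\bigotimes_iE_i$, where the factors are as follows.

1. If $\rho_i^\theta$ is not an unramified twist of $\rho_i$, then $E_i$ is the extended affine Hecke algebra of $\mathrm{GL}_{m_i}$. Its parameter is that of $\rho_i\otimes\rho_i$ in $\mathrm{GL}_{2n_i}(F')$.
2. Otherwise $E_i$ is the Hecke algebra of the Coxeter system $\widetilde C_{m_i}$, where $\widetilde C_1=\widetilde A_1$. The inner nodes have the parameter in (1). The two end nodes have the parameters of $\rho_i\otimes\pi_0$ given by Proposition 6.3.

Parameters equal to $1$ are allowed here.

*Proof.* Choose a constituent $\rho_{i,0}$ of $\rho_i$ on $\mathrm{GL}_{n_i}(F')^1$, and form $\sigma_0$ from these and $\pi_0$. Then $\widetilde W=\prod_i\Delta_i\wr S_{m_i}$, where $\Delta_i$ is infinite cyclic in case (1) and infinite dihedral in case (2).

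The permutations of the blocks, and the sign changes of the blocks, have the standard matrix representatives. In the orthogonal case we multiply a sign change by $(-1)^{n_i}$ on the space of $G_0$. These sign changes commute with $G_0$ and with the elements attached to other blocks.

Every central extension of $\Delta_i$ by $k^\times$ splits, because $\Delta_i$ is $\mathbb Z$ or a free product of two groups of order two. Choose a splitting of the extension defined by $\rho_{i,0}$. Use it on each tensor factor, and let $S_{m_i}$ permute the factors. This splits $\widehat W\to\widetilde W$.

Every reflection in $\widetilde W$ is represented in some $M_\alpha^1$. So we may take $\mathfrak H$ to be the set of all reflecting hyperplanes. Each $\gamma_H$ is a scalar multiple of the chosen lift of the reflection in $H$, and by equivariance the scalar is constant on conjugacy classes. Theorem 6.1 now gives the stated algebra. By (J2), its parameters are computed in the groups $M_\alpha$. ∎

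In one important case the simple modules can be listed.

**Corollary 8.2.** Let $G$ be any connected reductive group, and suppose that $q\equiv1\pmod\ell$. Suppose that the complex constants in (3.c), for all Levi subgroups of $G$, satisfy $a_\beta b_\beta\in q^{\mathbb Z}$ and $a_\beta/b_\beta\in q^{\mathbb Z}$. Then the series of $\sigma$ is in bijection with the $W$-orbits of pairs $(\sigma',\varrho)$. Here $\sigma'$ is an unramified twist of $\sigma$, and $\varrho$ is a simple module over a twisted group algebra of the stabiliser of $\sigma'$ in $W$.

The hypothesis on the constants is part of a conjecture of Lusztig. It is known for classical groups and in many other cases; see [Sol25].

*Proof.* Modulo $\ell$ we have $a_\beta=b_\beta=\pm1$, so (3.c) reduces to $1$. By Proposition 3.3, every $j_\alpha$ is constant. By Proposition 6.3, every $\gamma_H$ vanishes. Taking $\mathfrak H$ empty in Theorem 6.1 gives $\operatorname{End}_G(\Pi)\simeq\mathcal D$.

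This algebra is a crossed product of $B$ with the finite group $W$, and the simple $B$-modules correspond to the unramified twists of $\sigma$. Clifford theory and Theorem 7.1 complete the proof. ∎
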